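# Stably irrational intersections of quadrics of small codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general complex intersection of $r$ quadrics of dimension $d$ is not stably rational if $r$ is large and $1\le d\le r^{1.38}$, or if $r\ge4$ and $1\le d\le 2r-1$. The best previous bound was $d\le r+2$. In every dimension $d\ge 6$ we obtain smooth families of intersections of quadrics with both rational and stably irrational members.

## 1. Introduction

Let $X_{r,d}\subset\mathbb P^{d+r}_{\mathbb C}$ be a very general complete intersection of $r$ quadrics, of dimension $d\ge1$. It is Fano when $d\ge r$.

A smooth projective variety $X$ is *universally $\mathrm{CH}_0$-trivial* if $\deg:\mathrm{CH}_0(X_F)\to\mathbb Z$ is an isomorphism for every extension $F$ of the ground field. This is equivalent to the existence of an integral decomposition of the diagonal. Stably rational and retract rational varieties have this property [CTP].

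### Previous results

- Hassett, Pirutka and Tschinkel [HPT] proved that $X_{3,4}$ is not stably rational, while rational members are dense in its family.
- Nicaise and Ottem [NO, Corollary 7.8] proved that $X_{r,d}$ is not stably rational for $4\le d\le r+1$.
- Ottem [O, §6] proved in 2026 that $X_{4,6}$ is not universally $\mathrm{CH}_0$-trivial. He deduced that $X_{r,d}$ is not stably rational for $r\ge4$ and $3\le d\le r+2$.

To my knowledge, Ottem's bound is the best one known. The recent theorems of Hotchkiss [H], Böhning–Graf von Bothmer–Pirutka–Zhang [BBPZ] and Liang–Xu [LX] hold in all dimensions. For subvarieties of a single projective space, however, they require an equation of degree at least four. In the opposite direction, $X_{r,d}$ is rational for $d\ge r(r+1)/2-1$; see §6.

### New results

**Theorem A.** *Let $\theta<\log 12/\log 6=1.3868\ldots$. There is an $r_0$ such that, for all $r\ge r_0$ and $1\le d\le r^{\theta}$, the variety $X_{r,d}$ is not universally $\mathrm{CH}_0$-trivial. In particular it is neither stably rational nor retract rational.*

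Thus, in large dimension $d$, it suffices to have $d^{0.73}$ quadrics, where $d-2$ were needed before. The second theorem is explicit and improves the known range for every $r\geq 4$.

**Theorem B.** *If $r\ge4$ and $1\le d\le 2r-1$, then $X_{r,d}$ is not universally $\mathrm{CH}_0$-trivial.*

The first new case is that of four quadrics in $\mathbb P^{11}$. For four quadrics, only $\mathbb P^{12}$ is now undecided.

**Corollary C.** *The family of smooth $d$-dimensional intersections of $r$ quadrics has both rational and stably irrational members in each of the following cases:*

1. *$r\ge4$ and $d\in\{2r-2,\,2r-1\}$;*
2. *$r\ge r_0$ and $2r-2\le d\le r^\theta$, with $\theta$ and $r_0$ as in Theorem A.*

We do not claim that the rational members are dense.

### Method

Section 2 gives a valuative criterion for the failure of universal $\mathrm{CH}_0$-triviality. It is a variant of the specialization method of Voisin [V], Colliot-Thélène–Pirutka [CTP] and Schreieder [S], using symbols as in [CTO] and affine special fibres as in [LS]. Related valuation estimates appear in [BBPZ] and [LX]. Section 3 proves Theorem B by writing down explicit equations.

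The main new construction is in §4. We take quadrics that are homogeneous for the action of an $m$-dimensional torus, and divide the variables into up to $2^m$ blocks according to their weights modulo $2$. As in Springer's theorem on quadratic forms over valued fields, different blocks cannot cancel. The same quadrics can therefore control all the blocks at once. In §5 we find efficient weights in a random lattice.

## 2. A boundedness criterion

Let $k=\bigcup_n\mathbb C((a^{1/n}))$ be the field of Puiseux series, with valuation normalized by $v(a)=1$. It is algebraically closed.

A *valued extension* is a field $F\supset k$ with a valuation $v$, of any rank, extending that of $k$. Its value group $\Gamma_F$ satisfies $\mathbb Q\subset2\Gamma_F$. We use three terms.

- An element $x\in F$ is *bounded* if $v(x)\ge -n$ for some integer $n$. The bounded elements form a $k$-subalgebra of $F$.
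- An element $x\in F$ is *negligible* if $v(x)>n$ for every integer $n$. The negligible elements form an ideal in that subalgebra, and the inverse of an unbounded element is negligible.
- Elements $t_1,\dots,t_m\in F^\times$ are *independent* if their valuations are linearly independent in $\Gamma_F/2\Gamma_F$.

If the $t_i$ are independent, their valuations are also $\mathbb Z$-linearly independent, since $\Gamma_F$ is torsion-free. Distinct Laurent monomials in the $t_i$ then have distinct valuations.

Put
$$L_m^0=\mathbb C((\tau_1))\cdots((\tau_m)),\qquad L_m=\bigcup_n L_m^0((a^{1/n})).$$
Give $L_m$ the composite of the $a$-adic valuation and the standard rank $m$ valuation of $L^0_m$. It is a henselian valued extension of $k$, with value group $\mathbb Q\times\mathbb Z^m$ and residue field $\mathbb C$. The elements $\tau_1,\dots,\tau_m$ are independent.

**Definition.** A *reference scheme of type $(r,d)$* is an affine open subscheme
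$$Z\subset\{f_1=\dots=f_r=0\}\subset\mathbb A^{d+r}_k,\qquad \deg f_i\le2,$$
with units $t_1,\dots,t_m\in\mathcal O(Z)^\times$, $m\geq 1$, satisfying the following conditions.

- **(R1)** If $F$ is a valued extension and $x\in Z(F)$ is a point at which the $t_i$ are independent, then $f(x)$ is bounded for every $f\in\mathcal O(Z)$.
- **(R2)** There is a point $\xi\in Z(L_m)$ at which the $t_i$ are independent and the Jacobian matrix of $f_1,\dots,f_r$ has rank $r$.

The scheme $Z$ may be singular or reducible. It suffices to check (R1) on generators of the $k$-algebra $\mathcal O(Z)$.

**Proposition 1.** *Suppose that a reference scheme of type $(r,d)$ exists, with $d\ge1$. Then $X_{r',d}$ is not universally $\mathrm{CH}_0$-trivial for any $r'\ge r$.*

We use three standard results.

1. *Reciprocity* [GS, §7.4]. Let $\overline C$ be a smooth projective integral curve over a field $L$, and let $\beta\in K^M_{m+1}(L(\overline C))$. Then $\sum_xN_{\kappa(x)/L}\,\partial_x\beta=0$ in the Milnor group $K^M_m(L)$, where $x$ runs over the closed points.
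2. *Specialization* [F, §20.3]. For a proper scheme over a discrete valuation ring, there is a homomorphism from $\mathrm{CH}_0$ of the generic fibre to $\mathrm{CH}_0$ of the special fibre that sends each rational point to its reduction.
3. *Very general fibres* [CTP, Theorem 2.3]. In a smooth projective family over a complex variety, if one fibre is not universally $\mathrm{CH}_0$-trivial, then neither is a very general fibre.

*Proof.* Adding a variable $x$ and the equation $x=0$ turns type $(r,d)$ into type $(r+1,d)$. We may therefore assume $r'=r$. Write $L=L_m$. For a closed point $x\in Z_L$, put
$$\varepsilon(x)=N_{\kappa(x)/L}\{t_1(x),\dots,t_m(x)\}\in K^M_m(L)/2 ,$$
and extend $\varepsilon$ linearly to zero-cycles.

*Step 1: $\varepsilon$ factors through $\mathrm{CH}_0(Z_L)$.* Let $C\subset Z_L$ be a closed integral curve with smooth projective model $\overline C$. Let $\varphi\in L(C)^\times$ and $\beta=\{\varphi,t_1,\dots,t_m\}$. At a point $x$ of $\overline C$ lying over $C$, we have
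$$\partial_x\beta=\operatorname{ord}_x(\varphi)\,\{t_1(x),\dots,t_m(x)\}\pmod 2.$$
These points contribute $\varepsilon(\operatorname{div}\varphi)$ to the reciprocity sum. It remains to show that $\partial_x\beta=0$ modulo $2$ at every other point $x\in\overline C$.

Let $\kappa=\kappa(x)$. As a finite extension of $L$, it is henselian with residue field $\mathbb C$. The completion of $L(C)$ at $x$ is $F=\kappa((\varpi))$. Give $F$ the valuation
$$v(c\varpi^n+\text{higher terms})=(n,v(c))\in\mathbb Z\times\Gamma_\kappa,$$
with the lexicographic order. Then $F$ is a valued extension of $k$. By Hensel's lemma, every element of $F$ with valuation in $2\Gamma_F$ is a square.

Since $x$ does not lie over the affine curve $C$, some $f\in\mathcal O(Z)$ has a pole at $x$. This $f$ is unbounded in $F$. By (R1), the $t_i$ are not independent in $F$, so the product of some nonempty subset of them is a square. Since $\{u,u\}=\{u,-1\}$ and $-1$ is a square, it follows that $\{t_1,\dots,t_m\}=0$ in $K^M_m(F)/2$. Hence $\partial_x\beta=0$ modulo $2$.

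*Step 2: $\varepsilon(\xi)\neq0$, whereas $\varepsilon$ vanishes on $Z(k)$.* The second assertion holds because every element of $k$ is a square. For the first, consider the homomorphism
$$K^M_m(L)/2\to\textstyle\bigwedge^m(\Gamma_L/2\Gamma_L),\qquad\{u_1,\dots,u_m\}\mapsto v(u_1)\wedge\dots\wedge v(u_m).$$
It is well defined because $v(u)$ and $v(1-u)$ are equal unless one of them is zero. By (R2), it does not kill $\varepsilon(\xi)$.

*Step 3: smoothing.* Homogenize the $f_i$ to quadratic forms $F_i$. Choose quadratic forms $G_i$ over $k$ that define a smooth complete intersection, and put
$$\mathcal X=\{F_1+\sigma G_1=\dots=F_r+\sigma G_r=0\}\subset\mathbb P^{d+r}_{k[[\sigma]]}.$$
The generic fibre is a smooth complete intersection, because this is an open condition on the pencil and holds at $\sigma=\infty$. The special fibre $\mathcal X_0$ contains $Z$ as an open subscheme.

Let $\Omega=\bigcup_nk((\sigma^{1/n}))$, an algebraically closed field, and choose $P_0\in\mathcal X(\Omega)$. By (R2) and Hensel's lemma, $\xi$ lifts to a point $P\in\mathcal X(L[[\sigma]])$.

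Suppose that $\mathcal X_\Omega$ is universally $\mathrm{CH}_0$-trivial. Then $P$ and $P_0$ are rationally equivalent over $\bigcup_nL((\sigma^{1/n}))$, hence over some $L((\sigma^{1/n}))$. Specializing, we find that $\xi$ is rationally equivalent on $(\mathcal X_0)_L$ to a point of $\mathcal X_0(k)$. Restricting to $Z_L$ and applying Step 1 gives $\varepsilon(\xi)=0$, contradicting Step 2.

So $\mathcal X_\Omega$ is not universally $\mathrm{CH}_0$-trivial. The field $\Omega$ is algebraically closed of characteristic zero and has the cardinality of the continuum, so it is isomorphic to $\mathbb C$. We obtain a smooth complex intersection of $r$ quadrics, of dimension $d$, that is not universally $\mathrm{CH}_0$-trivial. Result 3 finishes the proof. ∎

The following example is a version of Gabber's construction on products of elliptic curves [G].

**Example 2.** Let $E_m\subset\mathbb A_k^{3m}$ be defined by
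$$t_it_i'=1,\qquad b_i^2=1+a(t_i+t_i')\qquad(1\le i\le m).$$
This is a reference scheme of type $(2m,m)$.

To check (R1), suppose that $v(t_i)\notin2\Gamma_F$. If $v(t_i)<-1$, then $v(b_i^2)=1+v(t_i)\notin2\Gamma_F$, which is impossible. The same argument applies to $t_i'$. Hence $t_i$, $t_i'$ and $b_i$ are bounded.

For (R2), take $t_i=\tau_i$ and $b_i=(1+a(\tau_i+\tau_i^{-1}))^{1/2}\in L^0_m[[a]]$. At this point the Jacobian matrix with respect to the $t_i'$ and $b_i$ is invertible.

## 3. Proof of Theorem B

We use the correspondence between intersections of quadrics containing a linear space and quadric bundles, as in [HPT, Proposition 6], where it is attributed to Beauville.

Fix $r\ge4$ and a subset $I\subset\{0,\dots,r-1\}$. Take the $2r-1+|I|$ variables
$$p,\ p',\quad x_1,\dots,x_{r-1},\quad y_2,\dots,y_{r-1},\quad z_i\ (i\in I),$$
and put $z_i=0$ for $i\notin I$. Define $r$ polynomials of degree two:
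$$\begin{aligned}
f_0&=z_0^2-a^{-1}p+y_2y_3-x_1p-x_2-\textstyle\sum_{j\ge4}x_j,\\
f_1&=z_1^2+y_2y_3+x_1p'-x_3+\textstyle\sum_{j\ge4}y_j,\\
f_2&=z_2^2+pp'+y_3+x_2y_2,\\
f_3&=z_3^2+pp'+y_2+x_3y_3,\\
f_j&=z_j^2+y_2+x_jy_j\qquad(4\le j\le r-1).
\end{aligned}$$
Let $Z$ be the open subscheme of their zero scheme on which $pp'\prod y_j\ne0$. Put
$$t_0=1,\qquad t_1=\frac p{p'},\qquad t_3=\frac{t_1}{y_3},\qquad t_j=\frac1{y_j}\quad(j=2\text{ or }j\ge4).$$
We claim that $Z$, with the units $t_1,\dots,t_{r-1}$, is a reference scheme of type $(r,\,r-1+|I|)$.

Use $t_1,\dots,t_{r-1}$ as coordinates in place of $p',y_2,\dots,y_{r-1}$. The equations $f_2,\dots,f_{r-1}$ eliminate $x_2,\dots,x_{r-1}$, and then $f_1$ eliminates $x_1$. All the $x_j$ cancel in $\sum t_if_i$. Thus $Z$ is the hypersurface in $\mathbb G_m^r\times\mathbb A^{I}$, with coordinates $(t,p;z)$, given by
$$a^{-1}p=\sum_{i\in I}t_iz_i^2+\mu p^2+g,\tag{1}$$
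where
$$\mu=\frac{t_2}{t_1}+\frac{t_3}{t_1},\qquad
g=\frac{t_1}{t_2t_3}+\frac{t_1^2}{t_2t_3}+\frac{t_3}{t_2}+\frac{t_1t_2}{t_3}+\sum_{j\ge4}\Big(\frac{t_j}{t_2}+\frac{t_1}{t_j}\Big).$$

*Verification of (R2).* Take $t_i=\tau_i$ for $i\geq 1$ and $z=0$. By Hensel's lemma, the equation $p=a(\mu p^2+g)$ has a simple root $p\in aL^0_{r-1}[[a]]$. This root is nonzero because $g\ne0$. At the resulting point of $Z$, the Jacobian matrix with respect to $p,x_1,\dots,x_{r-1}$ is invertible.

*Verification of (R1).* Consider a point at which $t_1,\dots,t_{r-1}$ are independent. Then $v(\mu)$ and $v(g)$ are the minima of the valuations of their monomials. Modulo squares:

- the monomials of $\mu$ are $t_1t_2$ and $t_1t_3$;
- the monomials of $g$ are $t_1t_2t_3$, $t_2t_3$, and $t_2t_j$, $t_1t_j$ for $j\ge4$.

These two lists are disjoint from each other and from $1,t_1,\dots,t_{r-1}$. The nonzero terms $t_iz_i^2$, $\mu p^2$, $g$ in (1) therefore have distinct valuations. Hence
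$$v(p)-1=\min\{v(t_iz_i^2),\ v(\mu p^2),\ v(g)\}.\tag{2}$$
In particular
$$-v(\mu)-1\le v(p)\le v(g)+1.\tag{3}$$

It follows that $v(\mu)+v(g)\ge-2$. So every product of a monomial of $\mu$ with a monomial of $g$ is bounded. Among these products are
$$t_2,\qquad \frac1{t_2},\qquad \frac{t_1}{t_3},\qquad\frac{t_3}{t_1},\qquad\frac{t_1}{t_2},\qquad\frac1{t_3}.$$
Thus $t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}$ are bounded. For $j\ge 4$, the products $t_j/t_1$ and $t_2/t_j$ show that $t_j^{\pm1}$ is bounded. Now (3) shows that $p^{\pm1}$ is bounded, and (2) shows that the $z_i$ are bounded. These functions generate $\mathcal O(Z)$, which proves the claim.

We have constructed reference schemes of type $(r,d)$ for $r\ge4$ and $r-1\le d\le2r-1$. For $3\le d<r-1$, use the one of type $(d+1,d)$. For $d=1,2$, use $E_d$. In each case Proposition 1 gives Theorem B. ∎

## 4. Reference schemes from lattice points

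For $A\subset\mathbb Z^m$, put $\operatorname{mid}(A)=\{(\alpha+\beta)/2:\alpha,\beta\in A\}$.

**Definition.** A *configuration* in $\mathbb Z^m$ consists of:

- a set $\mathcal C\subset\mathbb Z^m$ of vectors that are pairwise incongruent modulo $2$;
- a finite set $U\subset\mathbb Z^m$, and a subset $A_c\subset c+2U$ for each $c\in\mathcal C$;
- a list $s_1,\dots,s_n\in\mathbb Z^m$, with repetitions allowed, and an integer $h\ge1$.

We require that, for every $c\in\mathcal C$ and every $A'\subset A_c$,
$$|A'|\le h+\#\{i:s_i\in\operatorname{mid}(A')\}.\tag{4}$$
The *size* $M$ and the *cost* $R$ of the configuration are
$$M=\sum_c|A_c|,\qquad R=2m+\sum_{u\in U}\|u\|_1+n+h|\mathcal C|.$$

**Proposition 3.** *Given a configuration and an integer $d$ with $m\le d\le M-R$, there is a reference scheme of type $(r,d)$ for some $r\le R$.*

*Proof.* The sets $A_c$ are disjoint. Introduce a variable $y_\alpha$ for each $\alpha\in\bigcup A_c$.

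*Step 1: forms on one block.* Fix $c$. In the variables $y_\alpha$, $\alpha\in A_c$, take $h$ linear forms $\ell_{c,j}$ and the quadratic forms
$$Q_{i,c}=\sum_{\substack{\alpha,\beta\in A_c\\ \alpha+\beta=2s_i}}q_{i,\alpha,\beta}\,y_\alpha y_\beta\qquad(1\le i\le n),$$
all with general complex coefficients.

These forms have no common zero in projective space. Indeed, the points with support exactly $A'\subset A_c$ form a variety of dimension $|A'|-1$. Vanishing at one such point imposes $h+\#\{i:s_i\in\operatorname{mid}(A')\}$ independent linear conditions on the coefficients. By (4), this number is at least $|A'|$. So the incidence variety does not dominate the space of coefficients.

By the Nullstellensatz, there is no nonzero common zero over any extension of $\mathbb C$.

Replace the $\ell_{c,j}$ by a basis of their span. Let $w\le h|\mathcal C|$ be the total number of linear forms that remain, and put $Q_i=\sum_cQ_{i,c}$.

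*Step 2: the equations.* Start with the scheme $E_m$ of Example 2. Each monomial $t^u$, $u\in U$, is a product of $\|u\|_1$ of the coordinates $t_i,t_i'$. Adjoin the partial products as new coordinates, each defined by one quadratic equation. This does not change the scheme. We have now used at most $2m+\sum\|u\|_1$ equations, and each $t^u$ with $u\in U$ is a coordinate or the constant $1$.

Choose a set $J$ of $M-w$ indices such that the $y_\alpha$, $\alpha\in J$, and the $\ell_{c,j}$ together form a basis of the linear forms in $y$. Choose distinct $\alpha_1,\dots,\alpha_n\in J$, and a subset
$$J_0\subset J\smallsetminus\{\alpha_1,\dots,\alpha_n\},\qquad |J_0|=M-w-n-(d-m).$$
These choices are possible because $m\le d\le M-R$. Delete the variables indexed by $J_0$, setting them equal to zero in all formulas.

For $\alpha\in A_c$, write
$$Y_\alpha=t^{(\alpha-c)/2}\,y_\alpha,\qquad \mathbf Y_c=(Y_\alpha)_{\alpha\in A_c}.$$
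Each $Y_\alpha$ has degree at most two in our coordinates. Define $Z\subset E_m\times\mathbb A^{M-|J_0|}$ by the $n+w$ further equations
$$Q_i(y)=y_{\alpha_i},\qquad\ell_{c,j}(\mathbf Y_c)=0.\tag{5}$$
In total there are at most $R$ equations, all of degree at most two. The number of variables minus the number of equations is $m+M-|J_0|-n-w=d$.

*Step 3: (R2).* Take the point of Example 2 together with $y=0$. There the differentials of the equations (5) are, up to sign, the linear forms $y_{\alpha_i}$ and $\ell_{c,j}(\mathbf Y_c)$ in $y$. Each $Y_\alpha$ is a nonzero multiple of $y_\alpha$, so these forms are linearly independent by the choice of $J$ and $J_0$. The equations of the base do not involve $y$ and have independent differentials. Thus the whole Jacobian matrix has full rank.

*Step 4: (R1).* Consider a point of $Z(F)$ at which the $t_i$ are independent. By Example 2, all regular functions on $E_m$ are bounded at this point. In particular all Laurent monomials in $t$ are bounded. Suppose that some coordinate of $y$, equivalently some $Y_\alpha$, is unbounded.

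Choose $c\in\mathcal C$ and $\alpha\in A_c$ minimizing $v(t^cY_\alpha^2)$, and put $\eta=Y_\alpha$. By minimality, every $Y_\beta/\eta$ is bounded, and so is every $y_\beta/\eta$. Hence $\eta$ is unbounded and $1/\eta$ is negligible. The entries of $\mathbf Y_c/\eta$ have nonnegative valuation, and one of them equals $1$.

Let $c'\ne c$. Independence gives $v(t^{c'})\not\equiv v(t^c)$ modulo $2\Gamma_F$. So for $\beta\in A_{c'}$ we have the strict inequality $v(t^{c'}Y_\beta^2)>v(t^c\eta^2)$. Averaging two such inequalities gives
$$v(t^{c'}Y_\beta Y_{\beta'})>v(t^c\eta^2)\qquad(\beta,\beta'\in A_{c'}).\tag{6}$$

If $\beta,\beta'$ lie in any block $A_{c'}$ and $\beta+\beta'=2s_i$, then $t^{c'}Y_\beta Y_{\beta'}=t^{s_i}y_\beta y_{\beta'}$. The first equation in (5) can therefore be written as
$$\sum_{c'\in\mathcal C}t^{c'}Q_{i,c'}(\mathbf Y_{c'})=t^{s_i}y_{\alpha_i}.$$
Divide by $t^c\eta^2$. The right side becomes negligible. By (6), the terms with $c'\neq c$ have positive valuation. Thus
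$$v\big(Q_{i,c}(\mathbf Y_c/\eta)\big)>0\quad\text{for all }i.$$
Also $\ell_{c,j}(\mathbf Y_c/\eta)=0$ for all $j$. The reduction of $\mathbf Y_c/\eta$ is then a nonzero common zero of the $Q_{i,c}$ and $\ell_{c,j}$ over the residue field of $F$. That field contains $\mathbb C$, so this contradicts Step 1. ∎

## 5. Large configurations of small cost

Throughout this section $m$ is large. We write $X\lesssim Y$ if $X\le e^{o(m)}Y$, where the $o(m)$ term depends only on $m$. For $x\in\mathbb R^m$ and $\rho\geq 0$, put
$$N(x)=\frac{2\pi e}{m^3}\,|x|^2,\qquad D(x,\rho)=\{y\in\mathbb R^m:N(y-x)\le\rho\},$$
where $|x|$ is the Euclidean norm. By Stirling's formula,
$$\operatorname{vol}D(x,\rho)=e^{o(m)}m^m\rho^{m/2}.$$

### 5.1. A lattice with no crowded balls

The proof of the next lemma adapts the argument of Zyablov and Pinsker on list decoding of random linear codes [ZP].

**Lemma 4.** *There is a subgroup $\Lambda\subset\mathbb Z^m$ of finite odd index with the following properties.*

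(a) *$|\Lambda\cap D(x,\rho)|\lesssim\max(1,\rho)^{m/2}$ for all $x\in\mathbb R^m$ and $0\le\rho\le12$.*

(b) *$|\Lambda\cap D(x_*,12)|\gtrsim12^{m/2}$ for some $x_*\in\mathbb R^m$.*

*Proof.* Choose a prime $q$ with $m^2<q\le2m^2$, and an integer $l$ with $m^m\le q^l<qm^m$. Let $\Lambda$ be the kernel of a uniformly random homomorphism $\mathbb Z^m\to\mathbb F_q^l$. Its index divides $q^l$. Averaging over $x_*\in\mathbb R^m/\Lambda$ gives (b) for every such $\Lambda$.

For (a), it suffices to treat the $11m+1$ values $\rho\in\{1,1+\frac1m,\dots,12\}$. Put $j=\lceil\sqrt m\rceil$. Let $T_\rho$ be the set of tuples $(x_1,\dots,x_j)\in(\mathbb Z^m)^j$ such that:

- $x_1,\dots,x_j$ are linearly independent modulo $q$;
- the points $x_0=0,x_1,\dots,x_j$ lie in a common ball $D(x,\rho)$.

Let $\bar x_i$ be the centroid of $x_0,\dots,x_i$, and put $b=\pi e/(\rho m^2)$. The centroid minimizes the sum of squared distances, so a tuple in $T_\rho$ satisfies
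$$b\sum_{i=1}^j\frac i{i+1}|x_i-\bar x_{i-1}|^2=b\sum_{i=0}^j|x_i-\bar x_j|^2\le\frac{(j+1)m}2 .$$
Therefore
$$|T_\rho|\le e^{(j+1)m/2}\sum_{x_1,\dots,x_j\in\mathbb Z^m}\exp\Big(-b\sum_{i=1}^j\frac i{i+1}|x_i-\bar x_{i-1}|^2\Big).$$
For $\lambda>0$ and $y\in\mathbb R$, comparison with the integral gives $\sum_{z\in\mathbb Z}e^{-\lambda(z-y)^2}\le1+\sqrt{\pi/\lambda}$. Summing over $x_j,x_{j-1},\dots,x_1$ in that order, we get
$$\begin{aligned}
|T_\rho|&\le e^{(j+1)m/2}\prod_{i=1}^j\Big(\frac{i+1}i\Big)^{m/2}\big(1+m\sqrt{\rho/e}\big)^m\\
&=(e(j+1))^{m/2}\big(\sqrt e+m\sqrt\rho\big)^{jm}\\
&\le(e(j+1))^{m/2}\big(6m^m\rho^{m/2}\big)^j .
\end{aligned}$$
The last step uses $\rho\ge1$ and $(1+\sqrt e/m)^m<6$.

Each tuple in $T_\rho$ lies in $\Lambda^j$ with probability $q^{-lj}\le m^{-mj}$. By Markov's inequality, we can choose $\Lambda$ so that, for all $11m+1$ values of $\rho$,
$$|T_\rho\cap\Lambda^j|\le12m\,(e(j+1))^{m/2}\big(6\rho^{m/2}\big)^j.\tag{7}$$

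Now suppose that a ball $D(x,\rho)$ contains $K\ge2q^j$ points of $\Lambda$. After a translation, one of them is $0$. The points are distinct modulo $q$, because the ball has diameter $O(m^{3/2})<q$. Choose $x_1,\dots,x_j$ among them successively, each outside the span modulo $q$ of the earlier ones. This produces at least $(K/2)^j$ elements of $T_\rho\cap\Lambda^j$. By (7), the number $K$ of lattice points in any ball $D(x,\rho)$ therefore satisfies
$$K\le\max\Big(2q^j,\ 12\,(12m)^{1/j}(e(j+1))^{m/(2j)}\rho^{m/2}\Big)\le e^{O(\sqrt m\log m)}\rho^{m/2}.$$
This proves (a). ∎

### 5.2. The configuration

**Proposition 5.** *For all large $m$, there is a configuration in $\mathbb Z^m$ with $M\gtrsim12^{m/2}$ and $R\lesssim6^{m/2}$.*

*Proof.* Take $\Lambda$ and $x_*$ from Lemma 4, and put $A=\Lambda\cap D(x_*,12)$. Divide $A$ into its nonempty congruence classes modulo $2\mathbb Z^m$. Since $\Lambda$ has odd index, $\Lambda\cap2\mathbb Z^m=2\Lambda$. So each class $P$ lies in a coset of $2\Lambda$. Hence $\operatorname{mid}(P)\subset\Lambda$, and Lemma 4(a) gives
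$$|P\cap D(x,\rho)|\lesssim\max(1,\rho/4)^{m/2}\qquad(0\le\rho\le48).\tag{8}$$

We use two elementary facts. For $\alpha,\beta\in A$, the parallelogram law gives
$$N\Big(\frac{\alpha+\beta}2-x_*\Big)+N\Big(\frac{\alpha-\beta}2\Big)\le12.\tag{9}$$
For a nonempty subset $A'\subset A$ with centroid $\gamma$,
$$\operatorname*{avg}_{\alpha,\beta\in A'}N(\alpha-\beta)=2\operatorname*{avg}_{\alpha\in A'}N(\alpha-\gamma)\le24.\tag{10}$$

*Step 1: the sets $\mathcal C$, $A_c$ and $U$.* By (10), each class $P$ contains a point $c$ with $\operatorname{avg}_{\alpha\in P}N(\alpha-c)\le24$. Let $\mathcal C$ consist of one such point from each class, and put
$$A_c=P\cap D\big(c,\,24(1+\tfrac1m)\big),\qquad U=\Lambda\cap D\big(0,\,6(1+\tfrac1m)\big).$$
Then $A_c\subset c+2U$. Markov's inequality gives $|A_c|\ge|P|/(m+1)$, so $M\gtrsim12^{m/2}$. Each $u\in U$ satisfies $\|u\|_1\le\sqrt m\,|u|\le m^2$. By Lemma 4(a),
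$$\sum_{u\in U}\|u\|_1\lesssim6^{m/2}.\tag{11}$$

*Step 2: a long list of midpoints.* Put $S=\Lambda\cap D(x_*,9)$. For $s\in S$, let
$$\nu(s)=\max_{c\in\mathcal C}\#\{(\alpha,\beta)\in A_c^2:\alpha+\beta=2s\}.$$
We claim that
$$\sum_{s\in S}\nu(s)\lesssim9^{m/2}.\tag{12}$$

Cover $S$ by the $9m$ shells $\rho\le N(s-x_*)\le\rho+1/m$, where $\rho=0,\frac1m,\dots,9-\frac1m$. By Lemma 4(a), a shell contains $\lesssim\max(1,\rho)^{m/2}$ points of $S$. If $s$ is in this shell and $\alpha+\beta=2s$, then $\alpha\in D(s,12-\rho)$ by (9). So (8) gives $\nu(s)\lesssim\max(1,(12-\rho)/4)^{m/2}$. The claim follows because
$$\max(1,\rho)\cdot\max\Big(1,\frac{12-\rho}4\Big)\le9\qquad(0\le\rho\le9).$$

*Step 3: large subsets have many midpoints in $S$.* Let $A'\subset A_c$ be nonempty, with centroid $\gamma$. Suppose that fewer than $|A'|^2/m$ ordered pairs of elements of $A'$ have their midpoint in $S$.

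By (9), every pair has $N(\alpha-\beta)\le48$, and a pair with midpoint outside $S$ has $N(\alpha-\beta)<12$. By (10),
$$\operatorname*{avg}_{\alpha\in A'}N(\alpha-\gamma)\le6+\frac{18}m .$$
By Markov's inequality, at least $|A'|/(m+1)$ points of $A'$ lie in $D\big(\gamma,(6+\frac{18}m)(1+\frac1m)\big)$. Now (8) gives $|A'|\lesssim(3/2)^{m/2}$.

We can therefore choose an integer $h$ with
$$(3/2)^{m/2}\le h\lesssim(3/2)^{m/2}$$
such that every $A'\subset A_c$ with $|A'|>h$ has at least $|A'|^2/m$ ordered pairs with midpoint in $S$. For such a set $A'$, the definition of $\nu$ gives
$$\sum_{s\in S\cap\operatorname{mid}(A')}\nu(s)\ \ge\ \frac{|A'|^2}m\ \ge\ \frac hm\,|A'|.\tag{13}$$
Since $|\mathcal C|\le2^m$, we also have
$$h|\mathcal C|\lesssim6^{m/2}.\tag{14}$$

*Step 4: shortening the list.* Form the list in which each $s\in S$ appears $\nu(s)$ times. Keep each entry independently with probability $\delta=24m^2/h$, which is less than $1$ for large $m$. Let $s_1,\dots,s_n$ be the entries kept.

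Fix $A'\subset A_c$ of cardinality $x>h$. The number of indices $i$ with $s_i\in\operatorname{mid}(A')$ is a binomial random variable. By (13), its mean $E$ is at least $24mx$. By Chernoff's bound, the probability that it is at most $E/2$ is at most $e^{-E/8}$. So (4) fails for $A'$ with probability at most $e^{-3mx}$.

For large $m$ we have $|A|\le e^{2m}$, so there are at most $e^{2mx}$ sets $A'$ of cardinality $x$. Condition (4) is automatic when $|A'|\le h$. The probability that (4) fails for some $A'$ is therefore at most $\sum_{x\ge1}e^{-mx}<1/2$.

By Markov's inequality, $n\le2\delta\sum_s\nu(s)$ with probability at least $1/2$. Hence some outcome satisfies both this inequality and (4). By (12), it has
$$n\lesssim(2/3)^{m/2}\,9^{m/2}=6^{m/2}.$$
Together with (11) and (14), this gives $R\lesssim6^{m/2}$. ∎

### 5.3. Proof of Theorem A

We may assume $\theta\ge1$. Choose $\lambda>6$ with $\lambda^\theta<12$. Given a large $r$, let $m$ be the integer with
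$$\lambda^{m/2}\le r<\lambda^{(m+1)/2}.$$
For $r$ large enough, the configuration of Proposition 5 satisfies
$$R\le r\qquad\text{and}\qquad r^\theta<\lambda^{\theta(m+1)/2}\le M-R.$$
If $m\le d\le r^\theta$, apply Propositions 3 and 1. If $1\le d<m$, then $2d\le R\le r$, and we apply Proposition 1 to $E_d$. ∎

## 6. Rational members

Corollary C follows from Theorems A and B and the following classical fact.

**Lemma 6.** *Let $r\ge2$ and $d\ge2r-2$. A general intersection of $r$ quadrics in $\mathbb P^{d+r}_{\mathbb C}$ containing a fixed linear space $\Pi\simeq\mathbb P^{r-1}$ is smooth of dimension $d$ and rational.*

*Proof.* Choose coordinates $x_1,\dots,x_r,y_0,\dots,y_d$ with $\Pi=\{y=0\}$. The equations are
$$\sum_{j=1}^rx_j\,\ell_{ij}(y)+q_i(y)=0\qquad(1\le i\le r),$$
with $\ell_{ij}$ linear and $q_i$ quadratic. Bertini's theorem gives smoothness away from $\Pi$.

At a fixed point of $\Pi$, the Jacobian matrix with respect to $y$ depends linearly on the coefficients and runs over all $r\times(d+1)$ matrices. Its rank drops in codimension $d-r+2$, which exceeds $\dim\Pi=r-1$. So a general member is also smooth along $\Pi$.

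A smooth complete intersection of positive dimension is irreducible. The projection to $\mathbb P^d$ with coordinates $y$ is an isomorphism over the nonempty open set $\det(\ell_{ij}(y))\ne0$. ∎

If $r\geq 2$ and $d\ge r(r+1)/2-1$, every intersection of $r$ quadrics in $\mathbb P^{d+r}$ contains a $\mathbb P^{r-1}$ [DM, Théorème 2.1]. The variety of pairs $(X,\Pi)$ is irreducible, so Lemma 6 shows that $X_{r,d}$ is rational in this range.

For $r=4$ this is the range $d\ge9$, while Theorem B covers $d\le7$. For large $r$, the largest dimension in which $X_{r,d}$ is stably irrational lies between $r^{1.38}$ and $r(r+1)/2-2$. We do not determine its order of growth.
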